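# Minimal Perfect Hashing by Polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** A minimal perfect hash function on $n$ keys needs about $n\log_2 e$ bits. ShockHash comes within $O(\log n)$ bits of this bound in time $O(1.166^n)$. The best later tradeoff, Consensus, comes within $O(\varepsilon n)$ bits in time $O(n/\varepsilon)$. We reduce that time to $O(n\log^3(1/\varepsilon))$ for all $\varepsilon\ge n^{-\delta}$, where $\delta>0$ is an absolute constant. We also obtain $n\log_2e+n^{1-\Omega(1)}$ bits with constant worst-case query time and polynomial construction time, a polynomial improvement on the redundancy of Hagerup and Tholey. Neither result assumes free randomness. Finally, in the model of ShockHash, we come within $O(1)$ bits of the optimum in time $O(n^2)$.

## 1. Introduction

Write $\log=\log_2$ and $[a]=\{0,\dots,a-1\}$. A *minimal perfect hash function* (MPHF) for a set $S$ of $n$ keys is a data structure that evaluates a bijection $S\to[n]$. It may behave arbitrarily outside $S$. For large universes, the information-theoretic space bound is [FK, Me]
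$$\mathrm{OPT}=\log(n^n/n!)=n\log e-\tfrac12\log n-O(1).$$
Space beyond this is called *redundancy*.

### Previous results

The main theorem of Lehmann, Sanders and Walzer [LSW] states that bipartite ShockHash uses $n\log e+O(\log n)$ expected bits and is built in expected time $O(1.166^n)$. Hermann's MorphisHash [He] saves $\Theta(\log n)$ bits over ShockHash, still in exponential time.

The best known tradeoff between space and construction time is Consensus, by Lehmann, Sanders, Walzer and Ziegler [LSWZ]. For $\varepsilon\in[n^{-3/7},1]$ it has redundancy $O(\varepsilon n)$, construction time $O(n/\varepsilon)$ and query time $O(\log(1/\varepsilon))$. Its general seed-encoding theorem also permits smaller $\varepsilon$. The overhead there is $\varepsilon n+\log(1/\varepsilon)+O(1)$, a bound of order at least $\log n$. These three works assume free, fully random hash functions.

For constant query time, the best redundancy we know of is $O(n(\log\log n)^2/\log n)$. It is due to Hagerup and Tholey [HT], whose construction takes expected linear time and needs no free randomness.

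### New results

Theorems 1 and 2 concern a word RAM with $\Theta(\log n)$-bit words and a universe of size $n^{O(1)}$. The constructions are Las Vegas. Space and query bounds are worst case, and the space includes all hash functions and tables. There are absolute constants $\delta>0$ and $C$ such that the following hold for every $\varepsilon\in[n^{-\delta},1/2]$.

**Theorem 1.** *An MPHF with $n\log e+O(\varepsilon n)$ bits and query time $O(1+\log^C(1/\varepsilon)/\log n)$ can be built in expected time $O(n\log^3(1/\varepsilon))$.*

This improves the dependence of the construction time on $1/\varepsilon$ exponentially. It gives redundancy $O(n^{1-\delta})$ in time $O(n\log^3n)$, with polylogarithmic query time. For $\varepsilon\ge2^{-(\log n)^{1/C}}$ the query time is constant, so in that range both time bounds of Consensus are improved.

**Theorem 2.** *An MPHF with $n\log e+O(\varepsilon n)$ bits and query time $O(1)$ can be built in expected time $O(n/\varepsilon^{48})$.*

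Thus, for every $\gamma>0$, constant query time and redundancy $n^{1-\Omega(1)}$ are achievable in time $O(n^{1+\gamma})$.

The third theorem improves both bounds of the ShockHash theorem in its own model. In that model every seed names an independent, fully random hash function, and quantities depending only on $n$ are known.

**Theorem 3.** *In this model, an MPHF with $\mathrm{OPT}+O(1)$ expected bits can be built in expected time $O(n^2)$. A query reads $O(\log n)$ words and evaluates $O(\log n)$ hash functions.*

These results are asymptotic. Our $\delta$ is tiny and our $C$ is huge, and we make no claim of practicality. We do not improve the Consensus tradeoff for $n^{-3/7}\le\varepsilon<n^{-\delta}$.

### Method and credit

For Theorems 1 and 2, we split the keys into buckets and give each bucket a wasteful description $X$ with many valid values. A polar code, applied across buckets, samples valid descriptions while storing only the information they carry about the keys. To read the descriptions quickly, we also store intermediate values of the decoding circuit. These cost almost no space, because we add other parts of the data structure to them.

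We use several existing ideas:

- Polarization is due to Arıkan [Ar], and the randomized encoder to Korada and Urbanke [KU]. See [SBPW] for its use in channel simulation.
- Polynomial convergence of polarization appears in [GX], and pruning in [WD]. Lemma 7 is a self-contained variant that tracks the starting point.
- Song and Telatar [ST] treat perfect hashing as a sampling problem in order to prove space bounds.
- Adding a payload to intermediate values adapts the augmented retrieval of [H+1, H+2].
- Sharing random tables is the split-and-share method [DR].

Theorem 3 is independent of this machinery. It modifies Consensus so that its slack is spent before the string ends.

## 2. Local schemes

If $\varepsilon\ge(\log n)^{-1/2}$, Theorems 1 and 2 follow from [HT]. So assume that $n$ is large and $n^{-\delta}\le\varepsilon<(\log n)^{-1/2}$. Put
$$k=\lceil2\log(1/\varepsilon)\rceil,\qquad \eta=2^{-k},\qquad M=2^{3k},\qquad m=(1-\eta)M.$$
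Then $k\ge\log\log n$ is large, and $\eta k^3=O(\varepsilon)$.

No constant in an expression $2^{O(k)}$ will depend on $\delta$. We fix $\delta$ last, small enough that each such quantity is at most $n^{1/20}$. Arithmetic on $O(k)$-bit numbers takes constant time. Bits are added in $\mathbb F_2$, and $(a)_b$ denotes the falling factorial.

For a random bit $U$ with side information $W$, define
$$z(W)=2\sqrt{\Pr[U=0\mid W]\Pr[U=1\mid W]},\qquad Z(U\mid W)=\mathbb E\,z(W).$$
We use the standard inequality $H(U\mid W)\le Z(U\mid W)$.

**Definition.** A *local scheme* has a length $L\le12k^2M$ and a distribution on *labels*. Each label $y$ specifies two maps:

- a linear map $\lambda_y:\mathbb F_2^L\to\mathbb F_2^{O(k)}$ that depends only on an interval of at most $q$ coordinates;
- a function $\pi_y$ from the codomain of $\lambda_y$ to $[M]$.

A label and its maps can be generated in expected time $2^{O(k)}$. The *slot* of $y$ under $X\in\mathbb F_2^L$ is $\pi_y(\lambda_y(X))$.

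Let $Y$ be a tuple of $m$ independent labels. The scheme also specifies a conditional law of $X$ given $Y$, with three properties.

**(S1)** With probability $1-O(\eta)$, the $m$ slots are distinct.

**(S2)** $L-H(X\mid Y)\le M\log e+O(\eta M)$.

**(S3)** There is an online algorithm that is given $Y$ and then receives, one at a time, the bits of any $X$ of positive conditional probability. Before receiving $X_t$, it reports *weights* $(\omega_0,\omega_1)$ proportional to the law of $X_t$ given $Y,X_{<t}$. At the end it reports the slots. The weights are integers in $[0,2^{O(k^2)}]$, reported in floating point with relative error $2^{-ck}$ for any desired constant $c$. The total time is bounded by a function of $Y$ with mean $O(\tau M)$, where $\tau\le2^{O(k)}$.

One further parameter measures how far the bits are from being either uniform or determined. Put
$$Z_t=Z(X_t\mid Y,X_{<t}),\qquad a_t=\log\frac1{Z_t(1-Z_t)}\in[2,\infty].$$
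Let $\Lambda\in[2,k^3]$ be a known number such that
$$\sum_{t=1}^L(k/a_t)^{1/4}\le\Lambda M.\tag{1}$$
The choice $\Lambda=k^3$ always works, since $L\le12k^2M$ and $k$ is large.

**Proposition 4.** *A local scheme yields an MPHF with $n\log e+O(\eta k^3n)$ bits, expected construction time $O(n(\tau+k^3))$, and query time $O(1+q\Lambda^{O(1)}/\log n)$.*

**Lemma 5.** *There is a local scheme with $q=12k^2$, $\tau=k^2$ and $\Lambda=k^3$.*

**Lemma 6.** *There is a local scheme with $q=24k$, $\tau=2^{24k}$ and $\Lambda=O(1)$.*

Proposition 4 with Lemma 5 gives Theorem 1, and with Lemma 6 it gives Theorem 2. We prove the lemmas in Section 3 and the proposition in Sections 4 and 5.

## 3. The two schemes

### 3.1 Proof of Lemma 5

This scheme uses random linear forms, as in retrieval structures [DP]. Let $w=4k$. A label is a uniform pair $(j,\mathbf b)\in[M]\times\mathbb F_2^w$, and $j$ is its *group*. The string $X$ lists matrices $T_0,\dots,T_{M-1}\in\mathbb F_2^{3k\times w}$, each row by row. The slot of $(j,\mathbf b)$ is $T_j\mathbf b$, read as an element of $[M]$. Thus $q=12k^2$ and $L=12k^2M$.

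Call $Y$ *good* if the vectors within each group are linearly independent. For good $Y$, let $X$ be uniform among the strings that give distinct slots. Otherwise let $X$ be uniform.

**(S1).** The size $s$ of a group is binomial with mean at most 1, so $\mathbb E c^s\le e^{c-1}$ for $c\ge1$. A group of size $s$ is dependent with probability at most $2^{s-w}$. Hence $Y$ is bad with probability at most $Me2^{-w}=e\eta$.

**(S2).** For good $Y$, a uniform $X$ gives independent uniform slots. The fraction of strings that give distinct slots is therefore $(M)_m/M^m\ge M!/M^M\ge e^{-M}$. Thus $L-H(X\mid Y)\le M\log e$.

**(S3).** Test goodness by Gaussian elimination. For bad $Y$, always report $(1,1)$. For good $Y$, maintain for each binary prefix $\alpha$ the number $\mathrm{free}(\alpha)$ of slots with that prefix not used by completed groups.

Consider row $\ell$ of $T_j$, and call it $x$. Let $\mathbf B$ be the $s\times w$ matrix whose rows are the vectors of group $j$, and let $\mathbf B_1,\dots,\mathbf B_w$ be its columns. The next slot bits of the group are $\mathbf Bx$.

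For $p\in\mathbb F_2^s$, let $c_\alpha(p)$ count the labels of the group whose $\ell$-bit slot prefix is $\alpha$ when the next bits are $p$. The number of ways to extend these prefixes to distinct free slots is
$$\Omega_w(p)=\prod_{\alpha\in\{0,1\}^\ell}(\mathrm{free}(\alpha))_{c_\alpha(p)}.$$
The number of ways to place the later groups does not depend on the extension. So the conditional probability of $x$ is proportional to $\Omega_w(\mathbf Bx)$. Compute
$$\Omega_{t-1}(p)=\Omega_t(p)+\Omega_t(p+\mathbf B_t)\qquad(t=w,\dots,1).$$
Then $\Omega_t(x_1\mathbf B_1+\dots+x_t\mathbf B_t)$ is proportional to the probability of the prefix $x_1\dots x_t$. This gives the weights.

The weights are at most $2^wM^s=2^{O(k^2)}$, because $s\le w$. They are computed by $O(k)$ levels of additions and multiplications of nonnegative numbers, so $O(k)$-bit floating point gives the required accuracy.

A row costs $O(2^s(w+s^2))$, which has mean $O(k)$, and there are $3kM$ rows. Updating the counters costs $O(k)$ per label. Hence $\tau=k^2$. ∎

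### 3.2 Proof of Lemma 6

This scheme is hash-and-displace [BBD] with skewed group sizes, as in [HLPSW], except that it selects a random valid seed instead of the first one.

Let $w=24k$ and $J=\lceil M/k\rceil$. A label consists of a group $j\in\{1,\dots,J\}$, chosen with probability $(2j-1)/J^2$, and an independent uniform function $\pi:\{0,1\}^w\to[M]$. The string $X$ lists $w$-bit seeds $\sigma_J,\sigma_{J-1},\dots,\sigma_1$. The slot of $(j,\pi)$ is $\pi(\sigma_j)$. Thus $q=w$ and $L=Jw=O(M)$.

Process the groups in the order $J,\dots,1$. A seed is *valid* for a group if it sends the group's labels to distinct unused slots. Let $V_j$ be the set of valid seeds for group $j$. If this group or an earlier one has no valid seed, put $V_j=\{0,1\}^w$ instead. Choose $\sigma_j$ uniformly from $V_j$.

**(S3).** Enumerate $V_j$ and count its elements by prefix. This takes total time $O(2^wM)$.

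**(S1) and (S2).** Let $s_j$ be the size of group $j$, and put $x_j=j/J$. If all earlier groups were placed, the number of free slots before group $j$ is $F_j=M-m+\sum_{i\le j}s_i$. We have
$$\mu_j:=\mathbb Es_j\le2kx_j,\qquad \beta_j:=\mathbb EF_j/M=\eta+(1-\eta)x_j^2\ge\max(\eta,x_j^2).$$
Given the group sizes and a successful earlier history, the number of valid seeds is $\mathrm{Bin}(2^w,p_j)$, where $p_j=(F_j)_{s_j}/M^{s_j}$.

Let $\mathcal E$ be the event that, for every $j$:

1. $|F_j-\beta_jM|\le\eta M/k$;
2. $(2/x_j)^{s_j}\le2^{10k}$;
3. group $j$ has $(1\pm\eta)2^wp_j$ valid seeds.

By Hoeffding's inequality, condition 1 fails with probability at most $2J\exp(-2^{k+1}/k^2)$. Also $\mathbb E(2/x_j)^{s_j}\le\exp(2\mu_j/x_j)\le2^{6k}$. So condition 2 fails with probability at most $J2^{-4k}\le\eta$.

Assume conditions 1 and 2. Then $s_j\le10k\le\eta M/k$, so each of the $s_j$ factors of $p_j$ equals $\beta_j(1\pm2/k)$. Consequently
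$$\bigl|\log(1/p_j)-s_j\log(1/\beta_j)\bigr|\le40.\tag{2}$$
Moreover $s_j\log(1/\beta_j)\le2s_j\log(1/x_j)\le20k$, so $2^wp_j\ge2^{3k}$. By Chernoff's bound, condition 3 then fails with probability at most $2J\exp(-2^k/3)$. Thus $\Pr[\mathcal E]\ge1-2\eta$, which proves (S1).

By the chain rule, $L-H(X\mid Y)=\mathbb E\sum_j\log(2^w/|V_j|)$. Since $\prod_jp_j=(M)_m/M^m\ge e^{-M}$, the sum is at most $M\log e+2\eta J$ on $\mathcal E$. It is always at most $L=O(M)$. This proves (S2).

**The bound on $\Lambda$.** Fix $j$ and consider bit $t\in\{1,\dots,w\}$ of $\sigma_j$. Write $Z$ and $a$ for its parameters, and $x=x_j$.

Condition on $|V_j|=v$. By symmetry among the seeds, $V_j$ is then a uniform $v$-subset of $\{0,1\}^w$. For a prefix of length $t-1$, let $n_0,n_1$ count the elements of $V_j$ that continue it with 0 and with 1. The conditional value $Z(v)$ of the parameter satisfies
$$Z(v)=\frac1v\,\mathbb E\sum_{\text{prefixes}}2\sqrt{n_0n_1},\qquad 1-Z(v)=\frac1v\,\mathbb E\sum_{\text{prefixes}}(\sqrt{n_0}-\sqrt{n_1})^2.$$
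Each $n_b$ is hypergeometric with mean $\nu=v2^{-t}$ and variance at most $\nu$, and $\mathbb En_0n_1\le\nu^2$. Use $\sqrt{n_0n_1}\le n_0n_1$ and $(\sqrt{n_0}-\sqrt{n_1})^2\le2\sum_b(n_b-\nu)^2/\nu$. These give
$$Z(v)\le v2^{-t},\qquad1-Z(v)\le2^{t+1}/v.\tag{3}$$

Put $t_j=w-\mu_j\log(1/\beta_j)$ and $r=|t-t_j|$. Since $\log(1/\beta_j)\le2/x$, we have $t_j\in[20k,24k]$ and $r\le24k$. Chernoff's bound gives
$$\Pr[|s_j-\mu_j|>rx/8]\le2\exp\left(-\frac{(rx/8)^2}{2\mu_j+rx/8}\right)\le2\exp\left(-\frac{r^2x}{448k}\right).$$
If $\mathcal E$ holds and this deviation does not occur, then (2) and condition 3 give $\bigl|\log|V_j|-t_j\bigr|\le r/4+41$.

Apply the first bound of (3) if $t\ge t_j$, and the second otherwise. In both cases
$$Z(1-Z)\le2\eta+2e^{-r^2x/(448k)}+2^{42-3r/4}\le2^{44-r^2x/(576k)}.$$
The last step uses $r\le24k$ and $x\le1$. Together with $a\ge2$, this yields $a=\Omega((r+1)^2x/k)$. The left side of (1) is therefore
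$$O\Bigl(\sum_{j=1}^Jx_j^{-1/4}\sum_{t=1}^w\sqrt{\frac{k}{|t-t_j|+1}}\Bigr)=O\Bigl(k\sum_{j=1}^J(J/j)^{1/4}\Bigr)=O(M).\qquad∎$$

## 4. Polarization

Let $(U,W)$ and $(U',W')$ be independent copies of a bit with side information. Its *minus child* is the bit $U+U'$ with side information $(W,W')$. Its *plus child* is the bit $U'$ with side information $(W,W',U+U')$. Iterating gives $2^d$ descendants at depth $d$.

**Lemma 7.** *There is an absolute constant $\rho<1$ with the following property. Let $Z=Z(U\mid W)$, $a=\log\frac1{Z(1-Z)}$ and $0<\theta<1/2$. The fraction of depth-$d$ descendants whose parameter lies in $(\theta,1-\theta)$ is $O(\rho^d\log(2/\theta)/a)$.*

*Proof.* We first derive the standard relations between $Z$ and the parameters $Z^\pm$ of the children:
$$Z^+=Z^2,\qquad\sqrt{2Z^2-Z^4}\le Z^-\le2Z-Z^2.\tag{4}$$
Write $z=z(W)$ and $z'=z(W')$. Summing over the two values of $U+U'$ gives $Z^+=\mathbb Ezz'$. Biases multiply under addition, so $Z^-=\mathbb E\sqrt{z^2+z'^2-z^2z'^2}$.

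The square root is convex in each variable, so two applications of Jensen's inequality give the lower bound. It is also at most $z+z'-zz'$, because the difference of the squares is $2zz'(1-z)(1-z')$. This gives the upper bound.

Let $\phi=Z(1-Z)$, and define $\phi^\pm$ likewise. By (4), the numbers
$$\alpha=2Z-Z^2-Z^-,\qquad\beta=(Z^-)^2-2Z^2+Z^4$$
are nonnegative. They satisfy $2\alpha+\beta\ge(2Z-Z^2)^2-(2Z^2-Z^4)=2\phi^2$. Hence
$$\tfrac12(\phi^++\phi^-)=\phi-\tfrac12(\alpha+\beta)\le\phi-\tfrac12\phi^2.\tag{5}$$

Also by (4), $\phi^+\le2Z\phi$ and $\phi^-\le2Z(1-Z^2)^2\le8(1-Z)\phi$. Since $\min(Z,1-Z)\le2\phi$, both $\phi^\pm$ are at most $8\phi$, and one of them is at most $16\phi^2$.

Define the potential $\psi=1/a+2^{41}\phi$. If $\phi=0$, it vanishes at both children. Otherwise there are two cases.

- If $a\ge20$, both children have $a$-value at least $a-3\ge0.85a$, and one has at least $2a-4\ge1.8a$. The average of their reciprocals is at most $0.9/a$. By (5), the second term of $\psi$ does not increase on average.
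- If $a<20$, then by (5) the second term drops on average by at least $2^{40}\phi^2\ge1$. The first term is always at most $1/2$.

In both cases the average potential of the children is at most $\psi-0.1/a$. Since $\phi=2^{-a}\le1/a$, we have $\psi\le2^{42}/a$. The average potential thus contracts by the factor $\rho=1-2^{-46}$ at each level.

A descendant with parameter in $(\theta,1-\theta)$ has potential at least $1/\log(2/\theta)$. Markov's inequality completes the proof. ∎

## 5. Proof of Proposition 4

Set
$$D=\lceil k/\log(1/\rho)\rceil,\qquad N=2^D,\qquad\theta=(\eta/(NL))^2.$$
Then $\rho^D\le\eta$, $N=2^{O(k)}$ and $\log(1/\theta)=O(k)$.

### 5.1 The code

Take $N$ independent copies $(Y^{(i)},X^{(i)})$, $i\in[N]$, of the local scheme. Call their joint distribution the *ideal law*, and let $\mathbf X$ be the matrix with rows $X^{(i)}$.

For each coordinate $t$, form a complete binary tree of depth $D$. A node $v$ of depth $d$ carries a vector $U_v$ of $N/2^d$ bits, with side information $W_v[i]$ for each entry. At the root of tree $t$, put $U_v[i]=X^{(i)}_t$ and $W_v[i]=(Y^{(i)},X^{(i)}_{<t})$. The children of $v$ carry
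$$
\begin{aligned}
U_{v-}[i]&=U_v[2i]+U_v[2i+1],& W_{v-}[i]&=(W_v[2i],W_v[2i+1]),\\
U_{v+}[i]&=U_v[2i+1],& W_{v+}[i]&=(W_{v-}[i],U_{v-}[i]).
\end{aligned}\tag{6}
$$
For each $v$, the pairs $(U_v[i],W_v[i])$ are independent and identically distributed. Let $Z_v$ and $H_v$ be their common parameter and conditional entropy.

If $\omega,\omega'$ are weights for entries $2i,2i+1$ of $v$, then weights for entry $i$ of the children are
$$\omega^-_b=\omega_b\omega'_0+\omega_{b+1}\omega'_1,\qquad\omega^+_b=\omega_{b+U_{v-}[i]}\,\omega'_b.\tag{7}$$

**Precision.** The weights are integers below $2^{O(Nk^2)}$, so their floating-point exponents have $O(k)$ bits. Formula (7) has no subtraction. Hence zeros are exact, and relative error $\xi$ at the roots and in each operation gives relative error $O(N\xi)$ everywhere.

Choose $\xi=2^{-ck}$ with $c$ large enough that $N^2L\xi=o(\theta)$. Sampling $NL$ bits from the computed weights, with $O(k)$ random bits each, then introduces total variation error $o(\theta)$. We never sample a value of weight zero.

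**Estimating the parameters.** Sample the ideal law using (S3), and evaluate (6) and (7). At node $v$, the value $2\sqrt{\omega_0\omega_1}/(\omega_0+\omega_1)\in[0,1]$ estimates $Z_v$ with bias $o(\theta)$.

Average $O(\theta^{-2}\log(NL))$ repetitions to obtain $\hat Z_v$. This takes expected time $2^{O(k)}$. By Hoeffding's inequality, with probability at least $0.9$ we have $|\hat Z_v-Z_v|\le\theta$ for all $v$. We assume this until the last paragraph of the section.

**Pruning.** Descend from each root and classify the nodes as follows.

- If $\hat Z_v\ge1-2\theta$, make $v$ a *frozen leaf*.
- Otherwise, if $\hat Z_v\le2\theta$ or $v$ has depth $D$, make it a *stored leaf*.
- Otherwise keep both children.

Order the resulting forest by $t$ and then depth first, with minus before plus. By (6), the map from $\mathbf X$ to the leaf vectors is a linear bijection. For an assignment $u$ to the stored leaves, let $\Gamma u$ be the matrix whose stored leaves hold $u$ and whose frozen leaves are zero. Let $L_d$ be the number of nodes at depth $d$ in the pruned forest.

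**Lemma 8.** *The length of $u$ satisfies*
$$|u|\le NM(\log e+O(\eta k^3)).\tag{8}$$
*Moreover, for some $d_0=O(\log\Lambda)$ with $1\le d_0\le D$,*
$$\sum_{d\ge d_0}L_d/2^d\le M/4.\tag{9}$$

*Proof.* The chain rule gives $H_{v-}+H_{v+}=2H_v$. So the sum of $1-H_v$ over all entries of all leaves equals $N(L-H(X\mid Y))$. Every term of this sum is nonnegative.

A stored leaf with $\hat Z_v\le2\theta$ has $H_v\le3\theta$. Such leaves therefore hold at most $N(L-H(X\mid Y))+3\theta NL$ bits in total. Every other stored leaf has depth $D$, holds one bit, and has $Z_v\in(\theta,1-\theta)$. By Lemma 7 there are $O(\eta kNL)$ of these. Now (S2) gives (8).

Every internal node has $Z_v\in(\theta,1-\theta)$. For $d\ge1$, Lemma 7, the inequality $\min(1,x)\le x^{1/4}$ and (1) give
$$L_d/2^d\le\sum_t\min\bigl(1,O(\rho^dk/a_t)\bigr)=O(\rho^{d/4}\Lambda M).$$
Summing the geometric series gives (9) with $d_0=O(\log\Lambda)$. This is $O(\log k)$, hence at most $D$. ∎

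### 5.2 Encoding

**Lemma 9.** *Suppose we are given $N$ independent label tuples $\mathbf Y$ and an independent uniform matrix $\Delta\in\mathbb F_2^{N\times L}$. In expected time $O(NM(\tau+k^3))$ we can either abort or output $u$, so that the outcome $(\mathbf Y,\Gamma u+\Delta)$ is within total variation distance $O(\eta)$ of the ideal law. Aborting counts as a separate outcome.*

*Proof.* Traverse the forest in order, obtaining the weights at each root from (S3). At an internal node $v$, compute the minus weights and recurse. Then compute the plus weights and recurse. Finally recover $U_v$ from (6).

At a stored leaf, sample each entry according to its weights. At a frozen leaf, copy the corresponding leaf vector of $\Delta$, and abort if a copied value has weight zero.

The resulting matrix $\mathbf X$ agrees with $\Delta$ on the frozen leaves. Hence $\mathbf X=\Gamma u+\Delta$, where $u$ consists of the stored leaves of $\mathbf X+\Delta$. The time outside (S3) is $O(NLD)=O(NMk^3)$.

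By induction on (6), the collection $(W_v[i])_i$ carries exactly the same information as $\mathbf Y$ together with the leaf vectors preceding $v$. Under the ideal law, the entries of $U_v$ are therefore independent given this history, and their laws are given by their weights. So sampling at *all* leaves would produce the ideal law.

Our procedure instead uses fresh uniform bits at frozen leaves. Couple the two procedures bit by bit. The probability that they first differ at a given frozen entry is at most the following expectation under the ideal law:
$$\mathbb E\bigl|\Pr[U_v[i]=0\mid W_v[i]]-\tfrac12\bigr|=\tfrac12\mathbb E\sqrt{1-z^2}\le\tfrac12\sqrt{1-Z_v^2}\le2\sqrt\theta.$$
Here we used $Z_v\ge1-3\theta$. There are at most $NL$ frozen entries, so they contribute at most $2\eta$. Rounding adds $o(\theta)$. ∎

### 5.3 A layout with fast access

A *cell* is a string of $\kappa=\lfloor(\log n)/20\rfloor$ bits. Split $u$ into two parts:

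- $u^{\rm hi}$ holds the stored entries $U_v[i]$ at depths $d\ge d_0$, sorted by $(d,i,v)$.
- $u^{\rm lo}$ holds the others. An entry $U_v[i]$ at depth $d$ of tree $t$ is sorted by $(\lfloor i/2^{d_0-d}\rfloor,t)$.

**Deep levels.** Consider the matrix $\Gamma u$. For $d\ge d_0$ and $i\in[N/2^d]$, let $K_{d,i}$ list the bits $U_v[i]$ over all depth-$d$ nodes $v$ in order. Cut each such string into cells, padding with zeros, and let $G$ be the total number of these cells. By (9) and $M\ge\log^3n$,
$$G\kappa\le\sum_{d\ge d_0}(N/2^d)(L_d+\kappa)\le NM/2.$$

Each bit of $K_{d,i}$ is zero, is a bit of $u^{\rm hi}$, or is recovered from two children by (6). Children of consecutive internal nodes of one depth are consecutive at the next depth. So a cell of $K_{d,i}$ depends on at most $\kappa$ consecutive bits of $u^{\rm hi}$ and at most $2\kappa$ consecutive bits of $K_{d+1,\lfloor i/2\rfloor}$. Each cell $g$ is therefore a linear function $f_g$ of at most five cells: two from $u^{\rm hi}$ and three from the next depth.

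**Shallow levels.** Inverting (6) from depth $d_0$ up to the roots defines a linear map $\Phi$ with $\Gamma u=\Phi(u^{\rm lo},K)$. This map makes sense for arbitrary contents of the $G$ cells.

Fix $t$ and $b$. The $2^{d_0}$ bits $X_t^{(i)}$ with $\lfloor i/2^{d_0}\rfloor=b$ depend on at most $2^{d_0}$ input bits. These are the bits of $u^{\rm lo}$ with sort key $(b,t)$ and the bits of $K_{d_0,b}$ from tree $t$. Hence:

> (A) Any $q$ consecutive bits of a row of $\Phi(u^{\rm lo},K)$ depend on $O(1+q2^{d_0}/\kappa)$ cells of $u^{\rm lo}$ and $K$.

Pad $u^{\rm lo}$ with zeros to at least $G$ cells. If padding is needed, then afterwards $|u|\le2G\kappa\le NM$. So (8) still holds, even after rounding both parts up to whole cells.

**Adding a payload.** Given arbitrary cells $A_1,\dots,A_G$, define new cells $c_g$, deepest first, by
$$c_g=A_g+f_g(u^{\rm hi},c).\tag{10}$$
Here $f_g$ reads the already defined cells of $c$ in place of those of $K$. The resulting map $c(A,u^{\rm hi})$ is jointly linear, and $c(0,u^{\rm hi})=K$. Therefore
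$$\Phi(u^{\rm lo},c(A,u^{\rm hi}))=\Gamma u+\Phi(0,c(A,0)).\tag{11}$$
Thus the payload only shifts the output, by a matrix that can be computed before $u$ is chosen. By (10), each $A_g$ can be recovered from six cells of $c$ and $u^{\rm hi}$.

**Chains.** A *block* consists of $N$ label tuples. A *chain* consists of $R=2^k$ blocks, indexed by $r\in[R]$. Let $\Xi_0,\dots,\Xi_{R-1}$ be independent uniform $N\times L$ matrices, called *masks*.

Encode the blocks in order. Let $A^{(0)}=0$, and for $r>0$ let $A^{(r)}$ be the first $G$ cells of $u^{\rm lo}_{r-1}$. Apply Lemma 9 to block $r$ with
$$\Delta_r=\Xi_r+\Phi(0,c(A^{(r)},0))$$
to obtain $u_r$. On an abort, set $u_r=0$. The mask $\Xi_r$ is independent of the labels and $A^{(r)}$ jointly. So $\Delta_r$ is uniform and independent of the labels, as Lemma 9 requires.

For block $r$, store $u_r^{\rm hi}$, the cells $c^{(r)}=c(A^{(r)},u_r^{\rm hi})$, and $u_r^{\rm lo}$ without its first $G$ cells. For the last block, store those $G$ cells too. The chain occupies
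$$\sum_r|u_r|+G\kappa\le RNM(\log e+O(\eta k^3))\tag{12}$$
bits.

If block $r$ did not abort, then by (11) its sampled matrix is $\Xi_r+\Phi(u_r^{\rm lo},c^{(r)})$. Every omitted cell of $u_r^{\rm lo}$ is recovered from six cells of $c^{(r+1)}$ and $u^{\rm hi}_{r+1}$. Those six cells are stored explicitly, so there is no further recursion.

### 5.4 The complete data structure

**Buckets.** Let $I$ be the least multiple of $RN$ with $I\ge n/((1-3\eta)M)$. Then $IM=n+O(\eta n)$.

Hash each key to a *bucket* in $[I]$ and a *fingerprint* in $[2^{7k}]$. For this, use a uniform affine function modulo a prime $p=n^{O(1)}$ that exceeds $n^3$ and the universe size, and reduce the result modulo $2^{7k}I$. The values are pairwise independent, and each value has probability at most $(1+\eta)/(2^{7k}I)$.

*Reject* a bucket if it has more than $m$ keys or contains two equal fingerprints. We bound the expected number of keys affected.

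- The size $s$ of a bucket has mean $\mu\le(1-2\eta)M$ and variance at most $M$. If $s>m$, then $s-\mu\ge\eta M$, and so $s\le2(s-\mu)^2/(\eta^2M)$. Thus $\mathbb E[s\,\mathbf 1_{s>m}]\le2/\eta^2=2\eta M$.
- The expected number of key pairs with equal bucket and fingerprint is $O(nM/2^{7k})$. Each pair causes the rejection of at most $M$ further keys.

In total, $O(\eta n)$ keys are rejected in expectation. Empty the rejected buckets, and pad every bucket with unused fingerprints to size exactly $m$.

**Labels.** Arrange the buckets in chains, so that each has a position $(r,i)\in[R]\times[N]$ in its chain. Draw one independent label for each triple $(r,i,\text{fingerprint})$. All chains share these labels and the masks, which have total size $2^{O(k)}$.

Given the bucketing, the labels used within any one chain are independent. Encode each chain as in Section 5.3.

A bucket *fails* if it was rejected, if its block aborted, or if its slots are not distinct. By Lemma 9 and (S1), the last two events have probability $O(\eta)$ for each bucket. By linearity of expectation, failed buckets contain $O(\eta n)$ keys in expectation. No independence between chains is needed.

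**Making the function minimal.** For each successful bucket, store its number $s$ of real keys and the number of keys in earlier successful buckets. As in [PT], also store an array of $M-s$ entries of $3k$ bits. It redirects the slots $\ge s$ used by real keys to the slots below $s$ that no real key uses.

Give the keys of failed buckets the last output values, using one MPHF from [HT]. For $n'$ keys this takes $O(n'+\log n)$ bits, constant query time, and expected construction time $O(n'+\log n)$.

Suppose $n'=O(\eta n)$. The redirection arrays have at most $IM-n+n'=O(\eta n)$ entries in total. Flags, counts and pointers take $O(I\log n)=O(\eta n)$ bits, because $\log n\le2^k$.

**Queries.** Tabulate each $f_g$ together with the addresses of its inputs. Next consider a triple $(r,i,\text{fingerprint})$ with label $y$. By (A), the value $\lambda_y(X^{(i)})$ is a constant plus a sum of $O(1+q2^{d_0}/\kappa)$ linear functions of one cell each. Tabulate the constant, these functions, their cell addresses within a chain, and $\pi_y$.

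All chains share these tables. Their size and construction time are $2^{O(k)}2^{5\kappa}\operatorname{polylog}n=O(\sqrt n)$.

A query computes the key's bucket and fingerprint. If the bucket failed, it uses the fallback MPHF. Otherwise it obtains the slot from the tables, redirects it if necessary, and adds the bucket's offset. Since $2^{d_0}=\Lambda^{O(1)}$, this takes time $O(1+q\Lambda^{O(1)}/\log n)$.

By (12) and the bounds above, the total space is $n\log e+O(\eta k^3n)$.

**Restarts.** Restart the whole construction if the code violates (8) or (9), or if $n'$ exceeds a sufficiently large constant times $\eta n$. The estimates are accurate with probability at least $0.9$. So by Markov's inequality an attempt is accepted with probability at least $1/2$. Whether or not the estimates are accurate, an attempt takes expected time $O(n(\tau+k^3))$. An accepted attempt is always correct, because the slots of every successful bucket were checked. This proves Proposition 4, and with it Theorems 1 and 2. ∎

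## 6. Proof of Theorem 3

We use the splitting tree of [EMV], with the overlapping seeds and uneven slack of [LSWZ]. The new step is to truncate the string at $\lceil\mathrm{OPT}\rceil$ bits and show that a solution still exists with constant probability. Assume $n\ge2$.

**The tree.** The root has size $n$. A node of size $s\ge2$ has children of sizes $\lfloor s/2\rfloor$ and $\lceil s/2\rceil$. Number the internal nodes $1,\dots,n-1$ in breadth-first order. Node $i$ has depth at least $\lfloor\log i\rfloor$, so its size satisfies $s_i\le3n/i$.

A hash function for node $i$ sends each key left with probability $\lfloor s_i/2\rfloor/s_i$. It *succeeds* if exactly $\lfloor s_i/2\rfloor$ of the node's keys go left. Let $p_i$ be the success probability. This is the probability of the mode of a binomial distribution, so $p_i\ge1/(n+1)$. Stirling's formula gives $p_i=\Omega(s_i^{-1/2})$.

With $\chi(s)=s!/s^s$, we have $p_i=\chi(s_i)/\bigl(\chi(\lfloor s_i/2\rfloor)\chi(\lceil s_i/2\rceil)\bigr)$. The product over all nodes telescopes to $\prod_ip_i=2^{-\mathrm{OPT}}$.

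**The string.** Put $\ell=\lceil\mathrm{OPT}\rceil$ and $w=\lceil6\log n\rceil$. Let $P_0=1$ and $P_i=n^{1/4}i^{3/4}$ for $1\le i<n$, so that $\sum_{i=0}^{n-1}1/P_i\le5$. Define
$$\gamma_i=\sum_{j\le i}\log(1/p_j),\qquad\ell_i=\min\bigl(\ell,\lceil\gamma_i+\log P_i\rceil\bigr).$$
Then $0=\ell_0\le\dots\le\ell_{n-1}=\ell$, and
$$\gamma_i\le\ell_i\le\gamma_i+\log(2P_i),\qquad 2^{\ell_i-\gamma_{i-1}}\le2P_i/p_i\le2n(n+1).\tag{13}$$

In a string of $\ell$ bits, *fragment* $i$ is the set of positions in $(\ell_{i-1},\ell_i]$. *Window* $i$ is the set of existing positions in $(\ell_i-w,\ell_i]$. By (13), each window contains its fragment.

The seed of node $i$ consists of an attempt number, the index $i$, and the contents of window $i$. Call a string *valid* if all nodes succeed. A valid string defines an MPHF: a query follows the key to its leaf, reading one window per level.

**Search time.** For $i=1,\dots,n-1$, compute all prefixes of length $\ell_i$ that succeed at nodes $1,\dots,i$. Do so by extending each previous survivor in every possible way. Represent a survivor by its window, a pointer to its parent, and a persistent queue of the key sets still to be split. Such queues support operations in constant time [HM].

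By (13), the expected number of candidates tested at node $i$ is $2^{\ell_i-\gamma_{i-1}}\le2P_i/p_i$. Each test costs $O(s_i)$. One attempt therefore takes expected time
$$O\Bigl(\sum_iP_is_i^{3/2}\Bigr)=O\Bigl(n^{7/4}\sum_{i=1}^{n-1}i^{-3/4}\Bigr)=O(n^2).$$

**Success probability.** Let $Q$ count the valid strings. Then $\mathbb EQ=2^{\ell-\mathrm{OPT}}\ge1$.

For $\zeta\in\mathbb F_2^\ell$, let $T(\zeta)$ be the set of nodes on whose window $\zeta$ is nonzero. Consider two strings with difference $\zeta$, and expose the hash functions node by node. Given that both strings succeed at all earlier nodes, both succeed at node $i$ with probability $p_i^2$ if $i\in T(\zeta)$. Otherwise this probability is at most $p_i$. Hence
$$\mathbb EQ^2\le\mathbb EQ\cdot\sum_\zeta\prod_{i\in T(\zeta)}p_i.\tag{14}$$

Split $T(\zeta)$ into maximal runs $[a,b]$ of consecutive indices. The vector $\zeta$ vanishes on the fragments of nodes outside these runs. It is therefore determined by its restrictions to the intervals $(\ell_{a-1},\ell_b]$.

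Each restriction is nonzero. Indeed, window $a$ lies within the union of fragment $a$ and window $a-1$, and $\zeta$ vanishes on the latter (window 0 is empty). Define the *weight* of a run as the number of possible restrictions times $\prod_{i=a}^bp_i$.

- If $b<n-1$, then $\zeta$ vanishes on window $b+1$. There are at most $2^{\ell_{b+1}-w-\ell_{a-1}}$ nonzero restrictions. By (13), the weight is at most $2^{\ell_{b+1}-\gamma_b-w}\le2n(n+1)n^{-6}\le n^{-2}$.
- If $b=n-1$, a nonzero restriction forces $\ell_{a-1}<\ell$. Hence $\ell_{a-1}\ge\gamma_{a-1}+\log P_{a-1}$. The weight is at most $2^{\ell-\ell_{a-1}}2^{\gamma_{a-1}-\mathrm{OPT}}\le2/P_{a-1}$.

There are at most $n^2$ possible runs of the first kind, and each $\zeta$ has at most one run of the second kind. The sum in (14) is therefore at most
$$(1+n^{-2})^{n^2}\Bigl(1+\sum_i2/P_i\Bigr)\le11e<30.$$
By the Cauchy–Schwarz inequality, $\Pr[Q>0]\ge(\mathbb EQ)^2/\mathbb EQ^2\ge1/30$.

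Repeat with new attempt numbers until a valid string is found. Store that string, and store the attempt number in Elias gamma code. The expected number of attempts is at most 30. So the expected space is $\mathrm{OPT}+O(1)$ and the expected time is $O(n^2)$. ∎
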